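\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\HT}{\overline{\mathrm{HT}}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\eps}{\varepsilon}

\title{Homoclinic tangencies and finiteness of attractors\\ for vector fields in any dimension}
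\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every $C^1$ vector field on a closed manifold is a limit of vector fields with a homoclinic tangency, or of vector fields that robustly have finitely many quasi-attractors. The dimension is arbitrary and singularities are allowed. This proves for flows a conjecture of Bonatti and Palis.

Two steps can be used separately. The first is a Ma\~n\'e--Pujals--Sambarino theorem for singular $C^2$ flows in any dimension, which requires no contraction of the complementary bundle. The second is a perturbation that creates central expansion in all neutral quasi-attractors at once.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Homoclinic tangencies and the number of attractors}

A hyperbolic flow has finitely many attractors, and they capture most orbits. Hyperbolicity can fail robustly in several ways, with different effects on this picture. The Lorenz attractor is never hyperbolic, because it contains a singularity, but it remains a single attractor after perturbation. The situation is different near a \emph{homoclinic tangency}, that is, a non-transverse intersection between the stable and unstable manifolds of a hyperbolic periodic orbit. There Newhouse~\cite{N} found locally generic systems with infinitely many sinks, and Bonatti and D\'iaz~\cite{BD} found such systems in the $C^1$-topology. The finiteness of attractors is the first goal of Palis' program~\cite{P1,P2}, and one expects tangencies to be the only obstruction to it.

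Let $M$ be a closed manifold of dimension $d$. We denote by $\cX^1(M)$ the space of $C^1$ vector fields, and by $\HT$ the closure of the set of those having a homoclinic tangency. Let $(\varphi_t)$ be the flow of $X\in\cX^1(M)$. A \emph{trapping region} is a non-empty open set $U$ with $\varphi_t(\overline U)\subset U$ for $t>0$. A \emph{quasi-attractor} is a chain-recurrence class that is an intersection of trapping regions. Sinks and transitive attractors are quasi-attractors, and every trapping region contains a quasi-attractor. The following conjecture comes from~\cite{P2,B}; it is stated in this form, for diffeomorphisms, in~\cite{CPS}.

\begin{conjecture}[Bonatti, Palis]
The systems in a dense open subset of the complement of $\HT$ have finitely many quasi-attractors.
\end{conjecture}

\begin{maintheorem}
For any closed manifold $M$, there is a dense open subset of $\cX^1(M)\setminus\HT$ on which the number of quasi-attractors is finite and locally constant.
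\end{maintheorem}

In low dimension this follows from stronger structure theorems. Away from tangencies, Pujals and Sambarino~\cite{PS1} obtained the density of hyperbolicity for surface diffeomorphisms. Crovisier and Yang~\cite{CY}, after~\cite{ARH,GY}, obtained the density of singular hyperbolicity for three-dimensional vector fields. Such descriptions fail in higher dimension because of heterodimensional cycles.

For diffeomorphisms, finiteness was proved in sectionally dissipative regions~\cite{PS2}, and away from both tangencies and heterodimensional cycles~\cite{CP}. Crovisier, Potrie and Sambarino~\cite{CPS} proved it in partially hyperbolic sets with a one-dimensional center, and deduced the three-dimensional case apart from the number of sinks. For vector fields in any dimension, Gan, Yang and Zheng~\cite{GYZ} showed that generically, away from tangencies, each non-trivial quasi-attractor contains a periodic orbit. We use their theorem.

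The Main Theorem describes the future of most points.

\begin{corollary}\label{c.basins}
A generic $X\in\cX^1(M)\setminus\HT$ has finitely many sinks and sources. There are finitely many transitive sets $A_1,\dots,A_k$, each a sink or a homoclinic class, such that the $\omega$-limit set of every point in a residual subset of $M$ is one of them. The basin of each $A_i$ is residual in a neighborhood of $A_i$.
\end{corollary}

We do not prove that the $A_i$ are isolated. In particular we do not obtain Bonatti's stronger conjecture~\cite{B}, which asserts the finiteness of all the chain-recurrence classes.

\subsection{One-dimensional extremal bundles}

Morse--Smale vector fields are $C^1$-dense when $d\le2$, so we assume $d\geq3$. At a regular point $x$, let $\cN_x=X(x)^\perp$. The tangent flow induces on $\cN$ the \emph{linear Poincar\'e flow} $(\psi_t)$. We write $m(\cdot)$ for the minimal expansion of a linear map. An invariant splitting $\cN=F\oplus G$ is \emph{$T$-dominated} if
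\[
\|\psi_t|G(x)\|\le\tfrac12\,m(\psi_t|F(x))\qquad\text{for all }x\text{ and }t\geq T.
\]
Its \emph{index} is $\dim F$. We always write the most expanded bundle first, and a splitting on a set $\Lambda$ means a spl!!itting over $\Lambda\setminus\Sing(X)$.

Away from tangencies, a sink that contracts weakly has a dominated splitting of index one. The next theorem will prevent such sinks from accumulating.

\begin{theoremalph}\label{t.A}
Let $X$ be a $C^2$ vector field whose singularities and periodic orbits are hyperbolic. Let $\Lambda$ be an invariant compact set such that:
\begin{itemize}
\item[--] $\Lambda$ has a dominated splitting $F\oplus G$ of index one;
\item[--] at each singularity $\sigma\in\Lambda$, the eigenvalue with largest real part is unique, simple and positive, and the associated strong unstable curve meets $\Lambda$ only at $\sigma$.
\end{itemize}
Let $\mu$ be an ergodic measure on $\Lambda\setminus\Sing(X)$ whose Lyapunov exponent along $F$ is non-positive. Then the support of $\mu$ is a sink or a normally contracted torus carrying a minimal flow.
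\end{theoremalph}

Results of this type go back to Denjoy, Schwartz~\cite{S} and Ma\~n\'e~\cite{M} in dimension one. They were extended to surface diffeomorphisms in~\cite{PS1} and to three-dimensional flows in~\cite{ARH} and~\cite[Theorem A$'$]{CY}. The higher-dimensional versions in~\cite{PS2,CP} concern diffeomorphisms and assume that $G$ is uniformly or topologically contracted. A general version for diffeomorphisms has been announced by Crovisier, Pujals and Sambarino (see~\cite{CY,CPS}).

Like these works, we combine Schwartz's distortion estimate with a bound on the volume of disjoint rectangles. We do not build Markov boxes, and we do not first prove a topological expansion. Instead we compare a backward orbit with itself and sum directly over the times at which it repeats its initial segment.

\subsection{Quasi-attractors with a neutral direction}

A quasi-attractor that is not a sink may still be thin along a neutral direction. An example is the product of an Anosov flow with the identity of a circle, whose perturbations can have infinitely many quasi-attractors.

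\begin{theoremalph}\label{t.B}
A generic $X\in\cX^1(M)$ has the following property. Let $K$ be an invariant compact set without singularity, having a dominated splitting $\cN=F\oplus E^c\oplus G$ where $F$ is non-trivial and uniformly expanded, $\dim E^c=1$, and $G$ may be trivial. Then there are $c>0$ and a neighborhood $U$ of $K$ such that all but finitely many quasi-attractors contained in $U$ carry an invariant measure whose exponent along $E^c$ is at least $c$.
\end{theoremalph}

The closest earlier result is that of~\cite{CPS}, which relies on breaking the joint integrability of the strong bundles. Here we add a sawtooth at a very small scale. It expands $E^c$ outside a family of thin strips, and each unstable disc contains a point whose forward orbit avoids the strips.

\subsection{The role of the singularities}

Only finitely many quasi-attractors contain a singularity. The difficulty comes from the others, which could accumulate on a singularity, where invariant manifolds have no uniform size. We study them on the blowup introduced in~\cite{LGW,CY}. After zooming in on the singularity, their unstable manifolds converge to whole affine subspaces. Such a subspace either crosses the stable manifold of the singularity, or escapes along its strongest unstable direction. For a generic vector field we rule out both possibilities.

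\subsection*{Structure of the paper}
Section~\ref{s.discs} describes invariant discs near the singularities. Theorems~\ref{t.A} and~\ref{t.B} are proved in Sections~\ref{s.A} and~\ref{s.B}, which are independent of each other. The Main Theorem and Corollary~\ref{c.basins} are obtained in Section~\ref{s.generic}.

\section{Invariant discs near the singularities}\label{s.discs}

In this section $X$ is a $C^1$ vector field with hyperbolic singularities. We often use two properties of quasi-attractors: distinct ones are disjoint, and a point whose $\alpha$-limit set meets a quasi-attractor belongs to it.

\subsection{Rescaled flows}

\paragraph{The blowup.}
We identify a small vector $w\in\cN_x$ with the point $\exp_x(\|X(x)\|w)$. In these coordinates the holonomy of the flow defines the \emph{rescaled sectional flow} $P^*_t\colon\cN_x\to\cN_{\varphi_t(x)}$. Its derivative at $0$ is $\psi^*_t=\frac{\|X(x)\|}{\|X(\varphi_t x)\|}\psi_t$. The flows $\psi$ and $\psi^*$ have the same dominated splittings, and the same exponents for measures on $M\setminus\Sing(X)$.

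Let $\widehat M$ be the compact space obtained by replacing each singularity $\sigma$ by the projective space $PT_\sigma M$.

\begin{theorem}[{\cite[Theorem B and Section 2.5]{CY}}]\label{t.blowup}
If $X$ is $C^k$, $k\ge1$, then $\varphi$ and $\cN$ extend to $\widehat M$. For bounded $t$, the maps $P^*_t$ extend as a continuous family of $C^k$ maps defined on balls of uniform radius. Over $PT_\sigma M$ they form the rescaled sectional flow of the linear vector field $DX(\sigma)$.
\end{theorem}

A dominated splitting on $\Lambda$ extends continuously to the closure $\widehat\Lambda$ of $\Lambda\setminus\Sing(X)$ in $\widehat M$.

\paragraph{Expanding and contracting points.}
Let $F\oplus G$ be $T$-dominated on $\widehat\Lambda$; one of the bundles may be trivial. We set
\[
a(x)=\log m(\psi^*_T|F(x)),\qquad b(x)=\log\|\psi^*_T|G(x)\|,\qquad \theta=\tfrac12\log2 ,
\]
so that $b\le a-2\theta$. For $R\geq0$, a point $z\in\widehat\Lambda$ is \emph{$R$-expanding} if
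\[
\sum_{i=1}^k a(\varphi_{-iT}z)\geq k\theta-R\qquad\text{for all }k\geq0,
\]
and \emph{expanding} if one can take $R=0$. It is \emph{contracting} if $\sum_{i=0}^{k-1}b(\varphi_{iT}z)\le-k\theta$ for all $k\geq0$, which means that it is expanding for $-X$.

We use the following standard consequence of Theorem~\ref{t.blowup} and of the plaque family theorem (see~\cite{HPS} and~\cite[Sections 3.3, 3.4]{CY}). There is $\delta>0$ such that each $R$-expanding point $z$ has an \emph{unstable disc}. This is a $C^1$ graph over the ball of radius $\delta e^{-R}$ in $F(z)$, tangent to $F(z)$ at $0$, whose backward iterates are graphs of small slope and of exponentially decreasing diameter. It is unique and depends continuously on $z$. Contracting points have \emph{stable discs} tangent to $G$.

Nearby stable and unstable discs are joined by an orbit. This gives:

\begin{lemma}\label{l.meet}
For any compact set $Z\subset M\setminus\Sing(X)$ there is $\eps>0$ with the following property. If $z\in Z$ is an expanding point of a quasi-attractor $Q$, and if $z'$ is a contracting point with $d(z,z')<\eps$, then $\omega(z')\subset Q$.
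\end{lemma}

The next lemma is the usual selection argument of Pliss and Liao.

\begin{lemma}\label{l.select}
Let $y_n\in\widehat\Lambda$. Assume that $k\mapsto\sum_{i=0}^{k-1}(a(\varphi_{iT}y_n)-\theta)$ has a maximum at $k_n\geq0$, and that these maxima tend to $+\infty$. Then each $z_n=\varphi_{k_nT}(y_n)$ is contracting, and any limit of $(z_n)$ in $\widehat M$ is expanding.
\end{lemma}

\begin{proof}
The forward sums of $a-\theta$ from $z_n$ are non-positive, and $b\le a-2\theta$. The backward sums of length at most $k_n$ are non-negative, and $k_n\to\infty$.
\end{proof}

\subsection{The linear model}

A hyperbolic singularity $\sigma$ is \emph{simple} if the eigenvalues of $A=DX(\sigma)$ are simple and have distinct real parts, except for conjugate pairs. We list the real parts as $\rho_1\geq\dots\geq\rho_d$ and denote by $u(\sigma)$ the number of positive ones. When $\rho_v>\rho_{v+1}$, we write $T_\sigma M=E_{\le v}\oplus E_{>v}$ for the corresponding decomposition.

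Let $E^\tp$ be the line or plane associated with $\rho_1$. If $\rho_1>0$, it is tangent to a strong unstable manifold $W^\tp(\sigma)$. A \emph{top separatrix} is a connected component of $W^\tp(\sigma)\setminus\{\sigma\}$.

The fiber of $\cN$ at $[e]\in PT_\sigma M$ is identified with $T_\sigma M/\RR Ae$. Let $\rho_-(e)$ and $\rho_+(e)$ be the smallest and largest real parts along which $e$ has a non-zero component. The orbit of $[e]$ accumulates on the first of these eigenspaces in the past, and on the second in the future. Over the eigenspace of $\rho_j$, the exponents of $\psi^*$ are the numbers $\rho_i-\rho_j$, $i\ne j$.

\begin{lemma}\label{l.linear}
Assume that the orbit of $[e]$ has a dominated splitting $F\oplus G$ of index $v$.
\begin{enumerate}
\item If $\rho_-(e)<\rho_v$, then $\rho_v>\rho_{v+1}$ and $F([e])$ is the projection of $E_{\le v}$. This assumption holds when $[e]$ is expanding.
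\item If $\rho_+(e)>\rho_{v+2}$, then $\rho_{v+1}>\rho_{v+2}$ and $G([e])$ is the projection of $E_{>v+1}$. This assumption holds when $[e]$ is contracting.
\end{enumerate}
\end{lemma}

\begin{proof}
If $[e]$ is expanding, at least $v$ exponents are positive over its $\alpha$-limit set, so $\rho_-(e)<\rho_v$. Under this inequality, the list of exponents and the domination give $\rho_v>\rho_{v+1}$ and identify $F$ over the $\alpha$-limit set. Now $F$ is the only invariant bundle along the orbit of $[e]$ with this limit in the past. The second item is symmetric.
\end{proof}

For an expanding regular point $z$, let $W^u(z)$ be the union of the orbits that meet its unstable disc or the unstable disc of a point $\varphi_{-kT}(z)$, $k\ge 1$. If $z$ belongs to a quasi-attractor, so does $W^u(z)$.

\begin{proposition}\label{p.affine}
Let $z_n$ be expanding regular points, for a splitting of index $v\geq1$, that converge to a simple singularity $\sigma$. In a chart centered at $\sigma$, let $h_n$ be the homothety of ratio $1/\|z_n\|$, and assume that $h_n(z_n)\to e$. Then $e\notin E_{\le v}$, and any compact disc in $e+E_{\le v}$ is a $C^1$-limit of discs contained in $h_n(W^u(z_n))$.
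\end{proposition}

\begin{proof}
The point $[e]$ is expanding, so Lemma~\ref{l.linear} applies. Let $\kappa=\rho_v-\rho_-(e)$ and fix $t=kT$. There is a constant $C$, independent of $k$, such that
\[
\sum_{i=1}^ka(\varphi_{-iT}[e])\le\log m\big(\psi^*_t|F(\varphi_{-t}[e])\big)\le\kappa t+C .
\]
Hence for $n$ large $\varphi_{-t}(z_n)$ is $R$-expanding with $R=\kappa t-k\theta+C+1$. Its unstable disc has radius at least $c\,e^{k\theta-\kappa t}$.

The vector fields $(h_n)_*X$ converge to $A$ in the $C^1$-topology on compact sets. The unstable discs converge to the unstable disc of $\varphi_{-t}[e]$. By uniqueness, this last disc is the projection of $e^{-tA}e+E_{\le v}$ along the linear flow. Since $\|e^{-tA}e\|\geq c\,e^{-\rho_-(e)t}$, we obtain in this affine space a ball of radius $c\,e^{k\theta-\rho_vt}$ centered at $e^{-tA}e$. Its image by $e^{tA}$ contains the ball of radius $c\,e^{k\theta}$ centered at $e$ in $e+E_{\le v}$. As $k$ is arbitrary, this concludes the proof.
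\end{proof}

\begin{remark}\label{r.inclination}
Let $y\in W^s(\sigma)\setminus\{\sigma\}$ have a dominated splitting of index $v\le u(\sigma)$ along its orbit, and let $D\subset\cN_y$ be a $v$-disc through $0$ transverse to $G(y)$. The bundle $F$ is uniformly expanded over the $\omega$-limit set of $y$ in $\widehat M$. By the inclination lemma, the iterates of $D$ contain discs that approach the unstable discs of this set. So Proposition~\ref{p.affine} also holds for $z_n=\varphi_{t_n}(y)$, $t_n\to+\infty$, with $W^u(z_n)$ replaced by the forward orbit of $D$.
\end{remark}

\section{Expansion of one-dimensional extremal bundles}\label{s.A}

In this section we prove Theorem~\ref{t.A}.

\medskip\noindent
\textbf{Standing assumptions.} $X$, $\Lambda$ and $\mu$ are as in Theorem~\ref{t.A}, and the support $K$ of $\mu$ is not a sink. After rescaling time, the splitting is $1$-dominated.

\medskip\noindent
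\textbf{Notations.} We write $x_t=\varphi_t(x)$ and
\[
D_t(x)=\|\psi^*_t|F(x)\|,\qquad S^\pm_n(x)=\sum_{k=0}^nD_{\pm k}(x)\quad(0\le n\le\infty).
\]
The letters $C,c>0$ denote constants that may change from line to line. We fix $\tau\in(0,1/10)$ such that
\begin{equation}\label{e.tau}
d(x,x_t)\geq\tfrac\tau4\|X(x)\|\qquad\text{whenever }\tau/2\le|t|\le\tau,
\end{equation}
and a number $\delta>0$ much smaller than $\tau$.

If $\sigma\in\Lambda$ is a singularity, then $\widehat\Lambda\cap PT_\sigma M\subset PE_{>1}$. Otherwise orbits of $\Lambda$ would accumulate on a top separatrix. So $F$ is the projection of $E^\tp$ there, and it is uniformly expanded by $\psi^*$ over the singularities.

\subsection{Sums of derivatives}

\begin{lemma}\label{l.sums}
One has $S^-_\infty=\infty$ $\mu$-almost everywhere, and $\inf_{\widehat K}S^+_n\to\infty$ as $n\to\infty$.
\end{lemma}

\begin{proof}
We have $S^-_\infty(x_1)=1+S^-_\infty(x)/D_1(x)$. If $S_\infty^-$ were finite on a set of positive measure, it would be finite almost everywhere, and $\log D_1>\log S^-_\infty-\log S^-_\infty\circ\varphi_1$. The right-hand side is a bounded coboundary, so it has zero integral. The exponent of $\mu$ would then be positive.

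By Dini's theorem, the second assertion follows if $S^+_\infty=\infty$ at every point of $\widehat K$. This holds over the singularities. Assume that $S^+_\infty(y)<\infty$ at a regular point $y\in K$. By domination $\|\psi^*_{k-i}(y_i)\|\le CD_k(y)/D_i(y)$. Since $P_1^*$ is uniformly $C^2$, the numbers $r_k=\|P^*_k(w)\|/D_k(y)$ satisfy
\[
r_k\le C\|w\|+C\sum_{i<k}D_i(y)\,r_i^2 .
\]
So they are bounded for $w$ in a small ball of $\cN_y$, and on this ball $\|DP^*_k\|=O(D_k(y))\to0$. Take a recurrent $\mu$-typical orbit passing near $y$. At a late return, the holonomy contracts the ball into itself. This orbit converges to a sink, so $K$ is a sink, a contradiction.
\end{proof}

\subsection{Chains of intervals}

An \emph{$n$-chain} at a regular point $x\in K$ consists of a segment $I_n\subset F(x_{-n})$ with one endpoint at $0$, and of its images $I_t=P^*_{n-t}(I_n)\subset\cN_{x_{-t}}$, $0\le t\le n$. We require that the lengths satisfy $|I_k|\le\delta$ for all integers $0\le k\le n$. The \emph{total length} of the chain is $L=\sum_{k=0}^n|I_k|$.

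\paragraph{Distortion.}
Let $\Delta_k$ be the maximal slope of $I_k$ with respect to $F\oplus G$. Then $\Delta_n=0$ and $\Delta_{k-1}\le\frac23\Delta_k+C|I_k|$. Hence $\Delta_k\le C\delta$ and $\sum\Delta_k\le CL$. It follows that
\begin{equation}\label{e.dist}
e^{-CL}D_i(x_{-k})\le\frac{|I_{k-i}|}{|I_k|}\le e^{CL}D_i(x_{-k})\qquad(0\le i\le k\le n),
\end{equation}
and that the same holds with $CL$ replaced by $C\delta i$. Summing over $i$ gives
\begin{equation}\label{e.small}
|I_k|\le Le^{CL}/S^+_k(x_{-k}).
\end{equation}

\begin{lemma}\label{l.extend}
Given $L_0$, the following holds for any small $\ell>0$, uniformly in $x$ and $n$. Fix an orientation of $F(x)$. If no positively oriented $n$-chain at $x$ satisfies both $|I_0|\le\ell$ and $L=L_0$, then $S^-_n(x)\le L_0e^{CL_0}/\ell$.
\end{lemma}

\begin{proof}
A chain with $L\le L_0$ and $|I_0|\le\ell$ has all its lengths strictly smaller than $\delta$. For large $k$ this follows from~\eqref{e.small} and Lemma~\ref{l.sums}, and for the other $k$ from the choice of $\ell$. We can therefore lengthen $I_n$ continuously until $|I_0|=\ell$, keeping $L<L_0$. Then we apply~\eqref{e.dist}.
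\end{proof}

\paragraph{Good times.}
Fix $\alpha\in(0,\theta)$ smaller than the expansion rate of $F$ over the singularities. An integer $k\in[0,n]$ is \emph{good} if $D_i(x_{-k})\le e^{\alpha i}$ for $0\le i\le k$. Equivalently, $e^{\alpha i}D_{-i}(x)$ attains its maximum over $0\le i\le k$ at $i=k$.

For any $k$, the largest good $k'\le k$ satisfies $D_{k-k'}(x_{-k})\geq e^{\alpha(k-k')}$. Since $\delta$ is small, $|I_k|\le e^{-\alpha(k-k')/2}|I_{k'}|$. Therefore
\begin{equation}\label{e.good}
L\le C_1\sum_{k\text{ good}}|I_k|.
\end{equation}
From now on $x$ stays in a fixed compact set of regular points. By the choice of $\alpha$, the points $x_{-k}$ with $k$ good are then bounded away from the singularities.

\paragraph{Rectangles.}
Let $\xi$ be a $C^1$ function on $\cN_x$ that is $C^1$-close to the linear coordinate along $F$. Let $k$ be good. Since $\alpha<\theta$, the bundle $G$ is exponentially contracted from $x_{-k}$ until time $0$. So the level set of $\xi\circ P^*_k$ through any point of $I_k$ contains a disc of radius $\delta$ centered at this point, whose $i$-th image has diameter at most $C\delta e^{-ci}$ for $i\le k$. The \emph{rectangle} $R_k$ is the union of these discs, over the points of $I_k\setminus\{0\}$.

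Two good times $j<k$ \emph{overlap} if some orbit segment of duration at most $\tau$ meets both $R_j$ and $R_k$.

\begin{lemma}\label{l.volume}
There is $C_0$, independent of the chain and of its total length, such that $\sum_{k\in J}|I_k|\le C_0$ for any set $J$ of good times containing no overlapping pair.
\end{lemma}

\begin{proof}
Two points in the same disc of $R_k$ have orbits at summable distance up to time $k$. The argument for~\eqref{e.dist}, applied backwards to covectors, shows that $\|d(\xi\circ P^*_k)\|$ varies by a bounded factor on each disc. On $I_k$ this norm is comparable to the derivative of $\xi\circ P^*_k$ along $I_k$. By the coarea formula, the $(d-1)$-volume of $R_k$ is at least $c|I_k|$. As $\|X(x_{-k})\|$ is bounded below, the sets $\varphi_{[0,\tau]}(R_k)$, $k\in J$, have volume at least $c|I_k|$ in $M$. They are pairwise disjoint.
\end{proof}

We set $L_0=C_1(C_0+3)$ and consider only chains with $L\le L_0$. The letter $B$ denotes constants that may depend on $L_0$. By~\eqref{e.small} there is a function $\epsilon(t)\le C\delta$, decreasing to $0$, such that $|I_t|\le\epsilon(t)$ for all these chains.

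\begin{lemma}\label{l.overlap}
If $j<k$ overlap, there is a \emph{lag function} $s\colon[0,j]\to(\tau,\infty)$, with Lipschitz constant at most $C\delta$, such that:
\begin{enumerate}
\item $|s(t)-(k-j)|\le B$;
\item $d(x_{-t},x_{-t-s(t)})\le C\big(\epsilon(t)+\delta e^{-c(j-t)}\big)\|X(x_{-t})\|$;
\item $|I_k|\le B\,D_{-j}(x)\,|I_{\lfloor s(0)\rfloor}|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow an orbit that meets $R_j$ and $R_k$. When it crosses the section at $x_{-t}$, it also crosses the section at a point $x_{-t-s(t)}$, where $s$ is continuous and $s(j)=k-j+O(\tau)>\tau$. By~\eqref{e.tau} the lag never enters $[\tau/2,\tau]$. So it stays larger than $\tau$ and is defined down to $t=0$.

In the first section, the orbit is at distance at most $|I_t|+C\delta e^{-c(j-t)}$ from $0$. A similar bound holds in the second section. This gives the second item. Both bounds have integral at most $C(L+1)$. The derivative $s'(t)$ is bounded by a constant times their sum, which gives the first item.

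Finally, the norm of the derivative of the holonomy along the common orbit is comparable, up to a factor $B$, to each of $D_j(x_{-j})=1/D_{-j}(x)$ and $D_{k-s(0)}(x_{-k})$. With~\eqref{e.dist} this gives the third item.
\end{proof}

\subsection{Summability is an open property}

\begin{proposition}\label{p.open}
The set $K$ contains no singularity and no periodic orbit, and $S^-_\infty=\infty$ at every point of $K$.
\end{proposition}

\begin{proof}
Otherwise there is a regular point $p\in K$ with $S^-_\infty(p)<\infty$, in one of the following two cases.
\begin{itemize}
\item[(a)] $K$ contains a singularity or a periodic orbit $\gamma$. As $K$ is transitive and $\gamma\neq K$ is hyperbolic, we can take $p\in K\cap W^u(\gamma)\setminus\gamma$. The sum is finite because $F$ is expanded over $\gamma$. We choose $\delta$ much smaller than $\inf_{t\geq\tau/2}d(p,p_{-t})$, which is positive.
\item[(b)] $K$ contains no singularity and no periodic orbit.
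\end{itemize}
We will show that $S^-_\infty$ is bounded on a neighborhood of $p$ in $K$. This contradicts Lemma~\ref{l.sums}.

Fix $\ell$ as in Lemma~\ref{l.extend}, with $e^{CL_0}\ell\,(S^-_\infty(p)+1)\le1$, and let $A_0=L_0e^{CL_0}/\ell$. We then choose a large integer $N$, a much larger integer $m$, and finally any $x\in K$ so close to $p$ that $S^-_m(x)\le S^-_\infty(p)+1$. For a chain at $x$, let $\mathcal S$ be the set of values $s(0)$ given by the overlapping pairs $m\le j<k$.

\begin{claim}
No two elements of $\mathcal S\cup\{0\}$ differ by an amount in $[\tau,N]$.
\end{claim}

\begin{proof}
Otherwise let $s_1,s_2$ be the corresponding lag functions, with $\tau\le s_2(0)-s_1(0)\le N$; we allow $s_1\equiv0$. For $0\le t\le m/2$, define $e=e(t)$ by $s_2(t)=e+s_1(t+e)$. Then $e(0)\geq\tau/2$, and Lemma~\ref{l.overlap} gives $e(t)\le N+B$ and
\[
d(x_{-t},x_{-t-e(t)})\le C\big(\epsilon(t)+\delta e^{-cm/4}\big)\|X(x_{-t})\| .
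\]
By~\eqref{e.tau} and continuity, $e(t)>\tau$ for all these $t$. In case (a), the estimate at $t=0$ contradicts the choice of $\delta$. In case (b), we take $t=m/2$ and let $m\to\infty$. This produces a periodic orbit in $K$, a contradiction.
\end{proof}

We prove by induction that $S^-_n(x)\le A_0$. Assume that $S^-_{n-1}(x)\le A_0$, and consider an $n$-chain with $|I_0|\le\ell$ and $L\le L_0$. We divide its good times $k$ into three groups.
\begin{itemize}
\item[--] The times $k<m$ contribute at most $e^{CL_0}\ell S^-_m(x)\le1$ to $\sum|I_k|$.
\item[--] The times $k\geq m$ that overlap no good time in $[m,k)$ contribute at most $C_0$, by Lemma~\ref{l.volume}.
\item[--] Each remaining $k$ overlaps some good $j\in[m,k)$.
\end{itemize}
By the Claim, $\mathcal S$ is a union of clusters of diameter less than $\tau$, at distance more than $N$ from each other and from $0$. Let $\mathcal S'$ contain the integer part of one element of each cluster. By Lemma~\ref{l.overlap}, a time $k$ of the third group is determined by $j$ and by the cluster of $s(0)$, up to $B$ choices. So the third group contributes at most
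\[
B\sum_{j<n}D_{-j}(x)\sum_{s\in\mathcal S'}|I_s|\le BA_0\sum_{s\in\mathcal S'}|I_s| .
\]
By~\eqref{e.dist}, $|I_s|\,S^+_{N-2}(x_{-s})\le B\sum_{i=0}^{N-2}|I_{s-i}|$. For different $s\in\mathcal S'$ these sums involve disjoint sets of indices. The contribution is thus at most $BA_0L_0/\inf S^+_{N-2}$. By Lemma~\ref{l.sums}, this is less than $1$ for $N$ large.

Now~\eqref{e.good} gives $L\le C_1(C_0+2)<L_0$, and Lemma~\ref{l.extend} gives $S^-_n(x)\le A_0$.
\end{proof}

\subsection{The neutral case. Proof of Theorem~\ref{t.A}}

By Proposition~\ref{p.open}, $K$ is non-singular and no measure on $K$ has a positive exponent along $F$. So $G$ is uniformly contracted, the points of $K$ have strong stable manifolds $W^{ss}$ of dimension $d-2$, and $K$ has zero entropy by Ruelle's inequality.

It suffices to show that a minimal subset of $K$ is a normally contracted torus: it is then an attractor, and equals the transitive set $K$. Any ergodic measure on this subset satisfies the standing assumptions. We can thus assume that $K$ is minimal.

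In a small transverse section, the local stable manifolds of the orbits of $K$ define \emph{leaves} of codimension one, which are locally disjoint or equal. A point $p\in K$ is an \emph{endpoint} if its leaf $W$ cuts some ball centered at $p$, in the section at $p$, into two open halves, one of which is disjoint from $K$.

\begin{lemma}\label{l.endpoint}
$K$ has no endpoint.
\end{lemma}

\begin{proof}
Let $p$ be an endpoint and let $H$ be the empty half-ball. We take $\delta$ much smaller than its radius. We choose $\xi$ vanishing on $W$ and positive on $H$, and consider chains at $p$ with $I_0\setminus\{0\}\subset H$. Then $P^*_k(R_k)\subset H$ for each good $k$.

Suppose that $j<k$ overlap, and let $s=s(0)$. Project $P^*_{k-s}(\overline{R_k})$ along the flow to the section at $p$. We get a connected set of diameter at most $C\delta$. It meets $H$, and it contains a point of $K$. So it meets $W$ at a point $y$.

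The orbit of $y$ follows the chain and returns to the section at a point $y'\in H\cup W$. The orbit of $p$ follows the orbit of $y$. It returns at a point $p'\in K$ which is $C\delta$-close to $p$ and whose leaf contains $y'$. If this leaf were not $W$, then $p'$ would belong to $H$. Hence $p'\in W$.

Since $K$ has no periodic orbit and $\delta$ is small, the return time is large. So the holonomy contracts a disc of $W$ centered at $p$ into itself. Then $\omega(p)$ is a periodic orbit, a contradiction.

There is thus no overlap, and $L\le C_1C_0<L_0$ by Lemma~\ref{l.volume} and~\eqref{e.good}. Lemma~\ref{l.extend} gives $S^-_\infty(p)<\infty$, which contradicts Proposition~\ref{p.open}.
\end{proof}

A \emph{partner} of $y\in K$ is a point of $K\cap W^{ss}_{loc}(y)$ other than $y$. We first observe:
\begin{itemize}
\item[$(*)$] For $r>0$, the closed set of points having a partner at distance at least $r$ has empty interior in $K$.
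\end{itemize}
Indeed, otherwise every backward orbit enters this set with bounded gaps. So for any small $\eps$ there is a time $t$ such that, for each $y\in K$, the set $\varphi_{-t}(W^{ss}_\eps(y))$ contains two $\eps$-separated discs $W^{ss}_\eps$ centered on $K$. Iterating this property gives positive entropy.

By $(*)$ and Baire's theorem, some $y\in K$ has no partner. In the section at $y$, consider the leaves of the points of $K$ in a small closed ball around $y$. They cut the axis $F(y)$ along a compact set $Z$ containing $0$. As $y$ has no partner, the leaves passing near $0$ come only from points near $y$. If $0$ were not interior to $Z$, there would be endpoints of gaps of $Z$ arbitrarily close to $0$, and they would give endpoints of $K$. By Lemma~\ref{l.endpoint}, the leaves therefore fill a neighborhood of $y$.

It follows that for each $\eps>0$ the set $W^{ss}_\eps(K)$ is a neighborhood of $y$, and hence of $K$ by minimality. Consequently, if a point has a partner, all nearby points of $K$ have a partner close to it. By $(*)$, no point has a partner.

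We now use the theorem of Bonatti and Crovisier~\cite{BC2}: an invariant compact set that meets each of its strong stable manifolds in a single point lies in a locally invariant $C^1$ submanifold transverse to them. Here this submanifold is a surface. Since $W^{ss}_\eps(K)$ is a neighborhood of $K$, the set $K$ is open in the surface. So $K$ is a normally contracted closed surface carrying a minimal flow, hence a torus. This proves Theorem~\ref{t.A}.\qed

\subsection{A generic consequence}

For a periodic orbit $\gamma$, we denote by $\lambda_1(\gamma)\geq\dots\geq\lambda_{d-1}(\gamma)$ the exponents of the linear Poincar\'e flow.

\begin{corollary}\label{c.generic}
Let $X\in\cX^1(M)$ be generic, and let $K$ be an invariant compact set satisfying the two items of Theorem~\ref{t.A}. Then there are $c>0$ and a neighborhood $U$ of $K$ such that $\lambda_1\geq c$ for all but finitely many periodic orbits contained in $U$.
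\end{corollary}

\begin{proof}
We work on the projective bundle $PTM$, which does not depend on the vector field. Over a line $\ell$, consider the cocycle induced by $D\varphi_t$ on $TM/\ell$, divided by $\|D\varphi_t|\ell\|$. It depends continuously on the field and extends $\psi^*$.

Let $\Delta_X(K)$ be the compact set formed by the lines $\RR X(x)$, $x\in K\setminus \Sing(X)$, and by the spaces $PE_{>1}(\sigma)$, $\sigma\in K\cap\Sing(X)$. The cocycle has a dominated splitting of index one over this set. Take a small compact neighborhood $U$ of $K$, from a fixed countable family, that misses a point of each top separatrix of each singularity of $K$. For $Y$ near $X$, let $\Lambda_Y$ be the maximal invariant set in $U$.

An orbit passing near $\sigma$ in a direction far from $PE_{>1}$ follows a top separatrix and leaves $U$. So $\Delta_Y(\Lambda_Y)$ is contained in a small neighborhood of $\Delta_X(K)$, and it varies upper semi-continuously with $Y$ (compare with~\cite[Lemma 4.4]{LGW} and~\cite[Section 2.6]{CY}). In particular $\Lambda_Y$ satisfies the two items for all $Y$ near $X$.

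Let $\mathcal O_U$ be the interior of the set of fields with hyperbolic singularities for which $\Lambda_Y$ satisfies the two items. By Baire's theorem it is enough to prove the conclusion on a dense open subset of $\mathcal O_U$. Take a $C^2$-generic field $Y\in\mathcal O_U$. Its periodic orbits are hyperbolic and it has no normally contracted minimal torus~\cite[Theorem 8.1]{CY}.

Consider $Y_n\to Y$ and periodic orbits $\gamma_n\subset U$ of $Y_n$ with $\limsup\lambda_1(\gamma_n)\le0$. A limit of their measures on $PTM$ has an ergodic component whose exponent along $F$ is non-positive. This component is not carried by the singular fibers, so it is a sink of $Y$ by Theorem~\ref{t.A}. Hence infinitely many $\gamma_n$ are continuations of one sink.

Taking $Y_n=Y$ shows that $Y$ has finitely many sinks in $U$. The general case shows that, on a neighborhood of $Y$, the exponent $\lambda_1$ of all the other periodic orbits in $U$ is bounded below by a positive constant.
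\end{proof}

\section{Expanding a neutral direction}\label{s.B}

In this section we prove Theorem~\ref{t.B}.

\medskip\noindent
\textbf{Standing assumptions.} We fix a compact set $U$ and the dimension of $F$. Let $\mathcal O$ be the open set of fields $Y$ that do not vanish on $U$ and whose maximal invariant set $\Lambda_Y$ in $U$ has a splitting $F\oplus E^c\oplus G$ as in Theorem~\ref{t.B}. We fix a $C^\infty$ field $X\in\mathcal O$.

\medskip
Letting $U$ vary in a countable family, Theorem~\ref{t.B} follows from the next statement and Baire's theorem.

\begin{proposition}\label{p.B}
Any neighborhood of $X$ contains a non-empty open set $\mathcal V$ for which there are $\eps>0$ and $k$ with the following property. For each $Y\in\mathcal V$, all but at most $k$ quasi-attractors in $U$ carry an invariant measure with central exponent at least $\eps/2$.
\end{proposition}

\subsection{Orbits that avoid thin strips}

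The bundle $F$ lifts to a strong unstable bundle $E^{uu}$ of the tangent flow. We fix a thin cone field around $E^{uu}$. For $Y$ near $X$, the points of $\Lambda_Y$ have strong unstable discs of uniform radius, tangent to this cone field. A quasi-attractor in $U$ contains the discs of all its points.

Each point of $\Lambda_X$ lies in a flow box on which there is a smooth first integral $\xi$ of $X$ with $d\xi|F\neq0$ and $d\xi|E^c\ne0$. We cover $\Lambda_X$ by finitely many such boxes $O_\alpha$, with functions $\xi_\alpha$ defined on slightly larger boxes. The cone field is chosen so thin that $d\xi_\alpha$ is bounded away from zero on the discs tangent to it.

Given $r,\kappa>0$, a point $x$ is \emph{safe} if $d(\xi_\alpha(x)/r,\ZZ)\geq\kappa$ for each $\alpha$ such that $x\in O_\alpha$. The safe points form a closed set.

\begin{lemma}\label{l.safe}
There are $\kappa>0$ and a neighborhood $\mathcal U$ of $X$ such that the following holds for small $r$. If $Y\in\mathcal U$ and $\|Y-X\|_{C^0}\le\kappa r$, then each quasi-attractor of $Y$ in $U$ contains a forward orbit made of safe points.
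\end{lemma}

\begin{proof}
We choose successively $N$ large, $\beta$ small, $\kappa$ much smaller than $\beta/N$, and $\mathcal U$ small. Let $D$ be a strong unstable disc of radius $\beta r$ in the quasi-attractor. It suffices to find a sub-disc $D'\subset D$ that is safe during the time $[0,N]$ and whose image at time $N$ contains a disc of radius $\beta r$. Indeed, we can then iterate and take a nested intersection. The condition on the image holds for any sub-disc of radius $Ce^{-cN}\beta r$.

During a bounded time in a box, $\xi_\alpha$ varies by at most $C\kappa r$ along an orbit of $Y$. So it is enough to require that $d(\xi_\alpha\circ\varphi^Y_t/r,\ZZ)\geq C\kappa$ on $D'$, for a set of at most $CN$ pairs $(t,\alpha)$.

For such a pair, the function $\xi_\alpha\circ\varphi^Y_t$ oscillates on $D$ by less than $r/2$, by the choice of $\beta$. View $D$ as a graph over $E^{uu}$. Since $E^{uu}$ is expanded and dominates the other directions, the gradient of the function is nearly constant and has norm at least $c$. The forbidden set thus lies within distance $C\kappa r$ of a Lipschitz hypersurface of $D$.

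The proportion of forbidden centers for $D'$ is therefore at most $CN(e^{-cN}+\kappa/\beta)$, which is small.
\end{proof}

\subsection{The perturbation}

\paragraph{The effect on the cocycle.}
Choose continuous vector fields $Z^0_\alpha$, compactly supported in $O_\alpha$, that take values in $E^c$ on $\Lambda_X$ and satisfy $\sum_\alpha d\xi_\alpha(Z^0_\alpha)\geq2$ there. Over the flow of $X$ on $\Lambda_X$, consider the linear cocycle generated by
\begin{equation}\label{e.cocycle}
DX+\eps\sum_\alpha Z^0_\alpha\otimes d\xi_\alpha .
\end{equation}
It preserves $\RR X$, because $d\xi_\alpha(X)=0$. The induced cocycle on $\cN\simeq TM/\RR X$ preserves $E^c$. For small $\eps$ it is still dominated, with central bundle $E^c$, and the central exponent of each invariant measure has increased by at least $2\eps$.

We fix $\eps>0$ much smaller than $\kappa$. We then replace each $Z^0_\alpha$ by a smooth field $Z_\alpha$, so close to it that the increase remains at least $3\eps/2$.

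\paragraph{Protected periodic orbits.}
Consider an ergodic measure of $X$ on $\Lambda_X$ with central exponent at most $-\eps$. It is hyperbolic. For a large $T$ that does not depend on the measure, a set of points of positive measure is contracting for $E^c\oplus G$. By Katok's closing lemma~\cite{K} (or Liao's~\cite{L1}), such points are accumulated by periodic points whose stable discs are tangent to $E^c\oplus G$ and have uniform size.

We select finitely many of these periodic points, dense among all of them at a scale much smaller than this size. Their orbits form a finite family $\cP$ with the following property.
\begin{itemize}
\item[$(**)$] The support of any ergodic measure on $\Lambda_X$ with central exponent at most $-\eps$ contains a point $y$ such that any Lipschitz disc of the uniform radius, centered at $y$ and tangent to the cone field, meets $W^s(\gamma)$ for some $\gamma\in\cP$.
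\end{itemize}

\paragraph{The sawtooth.}
Let $s\colon\RR\to[-1,1]$ be smooth and $1$-periodic, with $|s'|\le1/\kappa$, and with $s'(t)=1$ whenever $d(t,\ZZ)\geq\kappa$. Let $\zeta_r$ be a smooth function that vanishes within distance $\sqrt r$ of $\cP$, equals $1$ beyond distance $2\sqrt r$, and satisfies $\|d\zeta_r\|\le C/\sqrt r$. We set
\[
X_r=X+\eps\,r\,\zeta_r\sum_\alpha s(\xi_\alpha/r)\,Z_\alpha ,
\]
and let $\mathcal V_r$ be the $C^1$-ball of radius $\eps r$ around $X_r$.

For small $r$, any $Y\in\mathcal V_r$ satisfies $\|Y-X\|_{C^1}\le C\eps/\kappa$ and $\|Y-X\|_{C^0}\le C\eps r\le\kappa r$. So $\mathcal V_r$ lies in the prescribed neighborhood and Lemma~\ref{l.safe} applies. At safe points where $\zeta_r=1$, we have
\begin{equation}\label{e.safe}
DY=DX+\eps\sum_\alpha Z_\alpha\otimes d\xi_\alpha+O(r).
\end{equation}
On the $\sqrt r$-neighborhood of $\gamma\in\cP$, the field $Y$ is $\eps r$-close to $X$ in the $C^1$-topology. So the continuation $\gamma_Y$ is the only orbit of $Y$ contained in the $\sqrt r/2$-neighborhood of $\gamma$.

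\subsection{Proof of Proposition~\ref{p.B}}

We show that for small $r$ and $Y\in\mathcal V_r$, each quasi-attractor in $U$ contains some $\gamma_Y$ or carries a measure with central exponent at least $\eps/2$. Otherwise there are $r_n\to0$, fields $Y_n\in\mathcal V_{r_n}$ and quasi-attractors $Q_n\subset U$ having neither property. We can assume that $Q_n$ converges to an $X$-invariant set $Q\subset\Lambda_X$.

\emph{The set $Q$ contains no orbit $\gamma\in\cP$.} Assume that it does. In a section at $\gamma$, choose a small box $B^u\times B^s$ adapted to the hyperbolic return map of $X$. For $n$ large, $Q_n$ contains a graph over $B^u$ in this box, tangent to the cone field. The return map of $Y_n$ preserves the cones and is $C^0$-close to that of $X$. So the image of such a graph contains another one, and $Q_n$ contains an orbit that stays close to $\gamma$ for all times.

This orbit is an $O(r_n)$-pseudo-orbit of $X$. By hyperbolicity it stays within $O(r_n)$ of $\gamma$. Hence it is $\gamma_{Y_n}$, which we have excluded.

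\emph{The set $Q$ contains an orbit of $\cP$.} By the previous step, $\zeta_{r_n}=1$ near $Q_n$. Lemma~\ref{l.safe} gives an invariant measure $\nu_n$ on $Q_n$ supported on safe points. We can assume that $\nu_n$ converges to an $X$-invariant measure $\nu$.

By~\eqref{e.safe} and the continuity of dominated bundles, the central exponent of $\nu_n$ converges to the central exponent of $\nu$ for the modified cocycle. So the central exponent of $\nu$ for $X$ is at most $\eps/2-3\eps/2=-\eps$, and the same holds for an ergodic component of $\nu$. Each point of $Q$ is the center of a Lipschitz disc contained in $Q$, obtained as a limit of strong unstable discs. By $(**)$, the set $Q$ contains an orbit of $\cP$.

This contradiction proves Proposition~\ref{p.B} and Theorem~\ref{t.B}.\qed

\section{$C^1$-generic vector fields away from tangencies}\label{s.generic}

\subsection{Known generic properties}

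We use the following results. Those first published for diffeomorphisms are used in their standard versions for flows, as in~\cite{GY,CY,GYZ}. Let $X$ be generic in $\cX^1(M)\setminus\HT$.
\begin{itemize}
\item[(G1)] The singularities are simple and the periodic orbits are hyperbolic. Only finitely many periodic orbits have period below a given bound.
\item[(G2)] If arbitrarily fine pseudo-orbits go from $x$ to $y$, then true orbits go from any neighborhood of $x$ to any neighborhood of $y$. The chain-recurrence class of a periodic orbit $\gamma$ is its homoclinic class $H(\gamma)$. See~\cite{BC1}.
\item[(G3)] The periodic orbits whose exponents are arbitrarily close to those of $\gamma$ are dense in $H(\gamma)$. See~\cite[Lemma 4.1]{BCDG}.
\item[(G4)] A quasi-attractor that is not a singularity contains a periodic orbit. See~\cite[Theorem A]{GYZ}.
\item[(G5)] There are $\eta,\eta',T>0$ with the following property. For a periodic orbit $\gamma$ of large period, let $\cN^u\oplus\cN^c\oplus\cN^s$ be the splitting associated with the exponents in $[\eta,\infty)$, $(-\eta,\eta)$ and $(-\infty,-\eta]$. Then $\dim\cN^c\le1$ and the splitting is $T$-dominated. Moreover the averages over $\gamma$ of $\log m(\psi_T|\cN^u)$ and of $-\log\|\psi_T|\cN^s\|$ are at least $\eta'$. See~\cite{W1,W2}.
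\end{itemize}

By (G5), a periodic orbit of large period with $\lambda_v>-\eta$ and $\lambda_{v+1}<\eta$ has a $T$-dominated splitting of index $v$. Suppose in addition that $\lambda_v\geq c>0$. After replacing $T$ by a multiple that depends only on $c$, the average of $a$ over the orbit exceeds $2\theta$. By the maximal ergodic theorem, some point of the orbit then has all its backward averages of $a$ at least $2\theta$. In the same way, $\lambda_{v+1}\le-c$ gives a contracting point.

We also use the connecting lemma~\cite{H,WX} together with the usual Baire principle. Given countably many open subsets of $\cX^1(M)$, a generic field that lies in the closure of one of them belongs to it.

\subsection{Classes containing a top separatrix}

We denote by $C(\sigma)$ the chain-recurrence class of a singularity $\sigma$. When $u(\sigma)=1$, the first part of the next lemma appears in~\cite{GY}.

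\begin{lemma}\label{l.top}
Let $X$ be generic and let $W$ be a top separatrix of $\sigma$ contained in $C(\sigma)$. Then $C(\sigma)=\overline W$ and this class is a quasi-attractor. Moreover it has no dominated splitting of index $v$ with $1\le v<u(\sigma)$.
\end{lemma}

\begin{proof}
Let $y$ be reached from $C(\sigma)$ by arbitrarily fine pseudo-orbits, and let $x\in W$. By (G2) and the connecting lemma at $x$, an arbitrarily small perturbation makes the continuation of $W$ meet any given neighborhood of $y$. This is an open property, so it holds for $X$. Thus $y\in\overline W\subset C(\sigma)$, which proves the first part. In particular $W^u(\sigma)\subset C(\sigma)$.

Assume that $W^u(\sigma)$ has a $T$-dominated splitting of index $v<u(\sigma)$, with $T$ an integer. This is a closed property of the field, because unstable manifolds vary continuously on compact parts. As $X$ is generic, it holds on a neighborhood of $X$. By the connecting lemma, some field in this neighborhood has a point $y\neq\sigma$ in $W^u(\sigma)\cap W^s(\sigma)$. We now work with this field.

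The $\alpha$-limit set of $y$ in $\widehat M$ lies in the projectivized unstable space. Since $v\le u(\sigma)-1$, the bundle $F$ over this set is contained in the projection of the unstable space. It follows that $F(y)$ is tangent to $W^u(\sigma)$. We apply Remark~\ref{r.inclination} to a disc of $W^u(\sigma)$ tangent to $F(y)$. It gives a non-zero stable vector $e$ such that $[e+e']$ belongs to the closure of $W^u(\sigma)$ in $\widehat M$, for every $e'\in E_{\le v}$.

Take $e'\in E^\tp\setminus\{0\}$. By Lemma~\ref{l.linear}, the spaces $F$ and $G$ at $[e+e']$ are the projections of $E_{\le v}$ and $E_{>v+1}$. They contain the projections of $Ae'$ and $Ae$ respectively. These two projections are opposite and non-zero, which is a contradiction.
\end{proof}

\subsection{Sequences of quasi-attractors}

\textbf{Standing assumptions.} $X$ is generic in $\cX^1(M)\setminus\HT$ and, aiming at a contradiction, has infinitely many quasi-attractors.

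\medskip
We choose distinct quasi-attractors $Q_n$ without singularity. By (G4) and (G2), $Q_n=H(\gamma_n)$ for a periodic orbit $\gamma_n$. Passing to a subsequence, each exponent $\lambda_i(\gamma_n)$ converges to a limit $\bar\lambda_i$. Let $v$ be the number of positive limits. A source is not a quasi-attractor, so $v\le d-2$.

Any Hausdorff limit of the $Q_n$ or of the $\gamma_n$ is chain-transitive. If it contains a singularity $\sigma$, then it is contained in $C(\sigma)$ and $\sigma$ is a saddle.

\begin{proposition}\label{p.zero}
We have $v\ne0$.
\end{proposition}

\begin{proof}
Assume that $\bar\lambda_1\le0$. We can suppose that $\gamma_n$ converges to a set $K$.

\paragraph{Case 1: $\lambda_1(\gamma_n)\le-\eta$ for infinitely many $n$.}
This is excluded by a theorem of Liao~\cite{L2}, extended by Yang and Zhang~\cite{YZ}. We recall the argument. By (G5), $\gamma_n$ contains a point $z_n$ that is contracting for $G=\cN$. If these points accumulate on a regular point, the basins of the sinks $\gamma_n$ overlap. Otherwise we can assume that they converge to a singularity $\sigma$. Proposition~\ref{p.affine} for $-X$ then gives an affine hyperplane $e+E_{>1}$ that crosses $E^\tp\setminus\{0\}$. So the basin of $\gamma_n$ contains one of the two top separatrices of $\sigma$, for all large $n$. This is impossible.

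\medskip
From now on $|\lambda_1(\gamma_n)|<\eta$. By (G5), the orbits $\gamma_n$ and the set $K$ have a $T$-dominated splitting of index one. At each singularity of $K$, the set $\widehat K$ contains a stable direction, so $\rho_1>\rho_2$ by Lemma~\ref{l.linear}.

\paragraph{Case 2: $K$ contains no top separatrix.}
Then Corollary~\ref{c.generic} gives $\bar\lambda_1>0$, a contradiction.

\paragraph{Case 3: $K$ contains a top separatrix.}
By Lemma~\ref{l.top}, $K$ is a quasi-attractor. It contains the unstable manifolds of its singularities, so the same lemma gives $u(\sigma)=1$ for each of them. By (G4), $K=H(\gamma)$ for a periodic orbit $\gamma$, and $\lambda_1(\gamma)>0$ since $\gamma$ is not a sink. We will show that $K$ meets $W^s(\gamma_n)$. This is absurd, because $K$ is disjoint from $Q_n$.

We enlarge $T$ so that $T\lambda_1(\gamma)>\theta$. For large $n$ we have $T\lambda_1(\gamma_n)<\theta$. Lemma~\ref{l.select} therefore applies to points $y_n\in\gamma_n$ converging to $\gamma$. It gives contracting points $z_n\in\gamma_n$ that converge, along a subsequence, to an expanding point $z\in\widehat K$. If $z$ is regular, Lemma~\ref{l.meet} concludes.

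Otherwise $z=[e]\in PT_\sigma M$, where $h_n(z_n)\to e$. By Lemma~\ref{l.linear}, $\rho_1>\rho_2>\rho_3$, and $F(z)$, $G(z)$ are the projections of $E_{\le1}$, $E_{>2}$. These projections are transverse, so the component $e_2$ of $e$ along the second eigenline is non-zero. Let $\Pi$ be the open half-plane $\RR_{>0}e_2+E_{\le1}$. Let $W^+$ be the set of points of $W^s(\sigma)$ whose orbits converge to $\sigma$ in the direction of $e_2$. It is one of the two components of the complement of $W^{ss}(\sigma)$, the manifold tangent to $E_{>2}$, in $W^s(\sigma)$.

\begin{claim}
$W^u(\gamma)$ has a transverse intersection with $W^s(\sigma)$ at a point of $W^+$.
\end{claim}

\begin{proof}
Follow $z_n$ backwards until it leaves a small ball around $\sigma$. These points accumulate on some $y\in K\cap W^s(\sigma)$. Suppose that $y\notin W^+\cup W^{ss}(\sigma)$. Then the orbit of $y$ converges to $\sigma$ in the direction of $-e_2$. For the flow induced by $A$ on the unit sphere, the closed half-circle of directions of $-\overline\Pi$ has arbitrarily small trapping neighborhoods. Hence $e\in-\overline\Pi$, which is false.

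So $y\in W^+\cup W^{ss}(\sigma)$. Since $W^u(\gamma)$ accumulates on $y$, the connecting lemma and a further small perturbation create a transverse intersection in $W^+$. This is an open property, so it holds for $X$.
\end{proof}

We apply Remark~\ref{r.inclination} to a curve of $W^u(\gamma)\subset K$ through this intersection. It shows that compact parts of $\Pi$ are $C^1$-limits of surfaces contained in $h_n(K)$. By Proposition~\ref{p.affine} for $-X$, compact parts of $e+E_{>2}$ are $C^1$-limits of discs contained in $h_n(W^s(\gamma_n))$. The affine space $e+E_{>2}$ meets $\Pi$ transversally. Hence $K$ meets $W^s(\gamma_n)$ for large $n$, as required.
\end{proof}

We thus have $v\geq1$. By (G3) and (G5), the sets $Q_n$ have a $T$-dominated splitting $F\oplus G$ of index $v$. We enlarge $T$ so that each $\gamma_n$ contains a point $p_n$ whose backward averages of $a$ are all at least $2\theta$. Passing to a subsequence, $Q_n$ converges to a set that we now call $K$.

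\begin{lemma}\label{l.far}
For large $n$, the expanding points of $Q_n$ are uniformly far from the singularities.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, expanding points $z_n\in Q_n$ converge to a singularity $\sigma$. By Proposition~\ref{p.affine}, the sets $h_n(Q_n)$ contain discs converging to arbitrarily large discs of an affine space $e+E_{\le v}$.

If $v\geq u(\sigma)$, this affine space meets the stable space transversally. So $Q_n$ meets $W^s(\sigma)$ and contains $\sigma$, a contradiction.

Assume that $v<u(\sigma)$. In a small ball around $\sigma$, fix a thin forward invariant cone around $E^\tp$. The orbits that remain in this cone for all negative times form $W^\tp_{loc}(\sigma)$. For $R$ large, the cone contains the vectors $e+Rw$, where $w$ is a unit vector of $E^\tp$.

If $E^\tp$ is a line, $Q_n$ thus contains a point of the cone that tends to $\sigma$. If $E^\tp$ is a plane, $Q_n$ contains a loop in the cone that winds once around $\sigma$ and shrinks to $\sigma$. We push this point or loop by the flow to the boundary of the ball, and let $n\to\infty$. In both cases $K$ contains a top separatrix. By Lemma~\ref{l.top}, $K=C(\sigma)$ and $K$ has no dominated splitting of index $v$, a contradiction.
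\end{proof}

\begin{lemma}\label{l.uniform}
The set $K$ has no singularity, and $F$ is uniformly expanded on $K$.
\end{lemma}

\begin{proof}
We first find $k_0$ such that, for large $n$, each expanding point $z\in Q_n$ has an expanding iterate $\varphi_{kT}(z)$ with $1\le k\le k_0$. Note that $\varphi_{kT}(z)$ is expanding at the first $k\geq1$ such that $\sum_{i<k}a(\varphi_{iT}z)\geq k\theta$. So if $k_0$ does not exist, there are expanding points $z_n\in Q_n$ converging, along a subsequence, to a point $z$ with $\sum_{i<k}a(\varphi_{iT}z)\le k\theta$ for all $k$. The point $z$ is contracting, and it is regular by Lemma~\ref{l.far}. By Lemma~\ref{l.meet}, infinitely many $Q_n$ contain $\omega(z)$, a contradiction.

Let $Z_n$ be the compact set of expanding points of $Q_n$. The set $\varphi_{[0,k_0T]}(Z_n)$ is compact and forward invariant. It contains a neighborhood of $p_n$ in the strong unstable manifold of this point, hence it contains $W^u(\gamma_n)$, which is dense in $Q_n$. So $Q_n=\varphi_{[0,k_0T]}(Z_n)$. With Lemma~\ref{l.far}, this gives both assertions.
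\end{proof}

\begin{theorem}\label{t.generic}
A generic $X\in\cX^1(M)\setminus\HT$ has finitely many quasi-attractors.
\end{theorem}

\begin{proof}
We continue under the standing assumptions. By Lemma~\ref{l.uniform}, after enlarging $T$, every point of $Q_n$ is expanding for $n$ large. If $\bar\lambda_{v+1}<0$, we can also assume that each $\gamma_n$ contains a contracting point. Two such points, in different $Q_n$, are arbitrarily close, and this contradicts Lemma~\ref{l.meet}.

Hence $\bar\lambda_{v+1}=0$. By (G3) and (G5), the sets $Q_n$ and $K$ have a uniformly dominated splitting $F\oplus E^c\oplus G'$ with $\dim E^c=1$. By Theorem~\ref{t.B}, there is $c>0$ such that each $Q_n$, $n$ large, carries an ergodic measure with central exponent at least $c$.

We now use the splitting $(F\oplus E^c)\oplus G'$ to define $a$ and the expanding and contracting points. For a large $T$ independent of $n$, these measures satisfy $\int a>2\theta$. So there is $x_n\in Q_n$ whose forward sums of $a-\theta$ are unbounded above. On the other hand, for large $n$ the forward sums of $a-\theta$ tend to $-\infty$ on $W^s(\gamma_n)\cap Q_n$, because $\lambda_{v+1}(\gamma_n)\to0$.

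Fix $n$ large, and apply Lemma~\ref{l.select} to points of $W^s(\gamma_n)\cap Q_n$ converging to $x_n$. In the limit we get a point of $Q_n$ that is both expanding and contracting. These points accumulate on the non-singular set $K$, and Lemma~\ref{l.meet} gives the final contradiction.
\end{proof}

\subsection{Proofs of the Main Theorem and of Corollary~\ref{c.basins}}

\begin{proof}[Proof of the Main Theorem]
The number $q(X)$ of quasi-attractors is the supremum of the cardinalities of finite families of trapping regions with pairwise disjoint closures. These regions can be chosen with boundary transverse to the flow, so they persist. Hence $q$ is lower semi-continuous.

By Theorem~\ref{t.generic}, the closed sets $\{q\le k\}$ cover a residual subset of $\cX^1(M)\setminus\HT$. By Baire's theorem, $q$ is locally bounded on a dense open subset. On any open set where $q$ is bounded, it attains its maximum on an open subset. So $q$ is finite and locally constant on a dense open subset of $\cX^1(M)\setminus\HT$.
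\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.basins}]
Sinks are quasi-attractors, and sources are sinks of $-X$. Let $A_1,\dots,A_k$ be the quasi-attractors of $X$. By (G4) and (G2), each of them is a sink or a homoclinic class, and hence is transitive. For a generic field, the $\omega$-limit set of each point in a residual subset of $M$ is a quasi-attractor~\cite{MP,BC1}. Finally, each $A_i$ has a trapping neighborhood disjoint from the other quasi-attractors, and its basin is residual in this neighborhood.
\end{proof}

\end{document}
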